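\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\vol{{\rm vol}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}
\title[Zariski decomposition in dimension three]{Divisorial filtrations and Zariski decomposition in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct six divisorial valuations of a three dimensional normal local ring whose multigraded multiplicity function is nowhere $C^3$ on an open cone, and is not given by intersection products on any birational model. The same construction gives a big line bundle on the blowup of $\PP^3$ at eighteen points which has no Zariski decomposition on any birational model, and a smooth rational threefold whose volume function is nowhere real analytic on an open subset of the big cone. None of this can happen in dimension two. The proofs rest on an exact formula for the volume as a series built from Markov numbers.
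\end{abstract}

\maketitle

\section{Introduction}
Mixed multiplicities of filtrations of $m_R$-primary ideals in a Noetherian local ring $R$ were introduced by Cutkosky, Sarkar and Srinivasan \cite{CSS}. They exist because the asymptotic colength of a {\it product} of filtrations is a polynomial in the indices. In this paper we study {\it intersections} of the filtrations of divisorial valuations, and the corresponding problems for big divisors on projective varieties.

Let $R$ be an excellent normal local ring of dimension $d$ and let $\nu_1,\ldots,\nu_r$ be divisorial valuations which dominate $R$. For $n\in\NN^r$, put
\begin{equation}\label{I1}
I_n=\{f\in R\mid \nu_i(f)\ge n_i\mbox{ for all }i\},\qquad P(n)=\lim_{m\rightarrow\infty}\frac{\lambda(R/I_{mn})}{m^d}.
\end{equation}
The limit exists by \cite[Theorem 1.1]{C2}. Our starting point is the description of $P$ in dimension two with which \cite{CSS} concludes.

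\begin{Theorem}(\cite{CHR} and \cite[Section 7]{CSS})\label{Thm0}
Suppose that $d=2$ and that the $\nu_i$ are given by the exceptional curves of a resolution of singularities. Then $P$ is piecewise polynomial. For each $n$ there is an exceptional $\QQ$-divisor $\Theta$ such that $-\Theta$ is nef, $\nu_i(\Theta)\ge n_i$ for all $i$, and $P(n)=-\frac12(\Theta^2)$.
\end{Theorem}

The divisor $\Theta$ comes from Zariski decomposition \cite{Z}. In dimension three, multiplicities of divisorial filtrations can be irrational \cite{C3}, so real coefficients must be allowed. In every dimension the multiplicity is a limit of intersection products on higher and higher models (see \cite{BLQ} and \cite{C4}). One would like to know whether a single model suffices, and whether $P$ is at least piecewise analytic. Both answers are already negative in dimension three.

\begin{Theorem}\label{ThmA}
Let $R$ be the local ring at the origin of the normal hypersurface
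$$
x_0x_1x_2x_3=(x_0+x_1+x_2+x_3)^5
$$
in $\CC^4$. There are divisorial valuations $\nu_1,\ldots,\nu_6$ dominating $R$, and an open cone $U\subset \RR_{>0}^6$ containing $(1,\ldots,1)$, such that $P$ extends to a continuous homogeneous function on $U$ with the following properties.
\begin{enumerate}
\item[1)] The points at which $P$ is not three times differentiable are dense in $U$.
\item[2)] For a dense set of rational $n\in U$, no normal projective birational model of ${\rm Spec}(R)$ carries an $\RR$-Cartier divisor $\Theta$ supported over $m_R$ such that $-\Theta$ is nef, $\nu_i(\Theta)\ge n_i$ for all $i$, and $P(n)=\frac16(\Theta^3)$.
\end{enumerate}
\end{Theorem}

These are the local forms of two questions on linear systems. Let $L$ be a big divisor on a normal projective variety $Y$ of dimension $d$. We say that $L$ {\it has a Zariski decomposition} if there is a birational morphism $\mu$ from a smooth projective variety to $Y$ and an expression
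$$
\mu^*L=P+N
$$
with $P$ a nef $\RR$-divisor, $N$ an effective $\RR$-divisor and $(P^d)=\vol(L)$. This is a weak requirement. A decomposition on any model in the sense of Cutkosky, Kawamata and Moriwaki, of Fujita, or of Nakayama satisfies it (see \cite{Pr} for these notions).

Zariski decompositions exist on surfaces. Cutkosky \cite{C1} showed that on threefolds one must allow irrational coefficients. Nakayama \cite[Chapter IV]{N} found a big divisor on a fourfold which has no Zariski decomposition. Lesieutre \cite{Le} found a counterexample on a threefold, but it is an $\RR$-divisor which is not big. As far as we know, the problem has remained open for big divisors on threefolds. The following theorem settles it.

\begin{Theorem}\label{ThmB}
Let $X$ be the blowup of $\PP^3$ at eighteen points, three on each edge of a tetrahedron and none at a vertex. Let $h$ be the pullback of a plane. For $i=1,2,3$, let $S_i$ be the sum of the six exceptional divisors over the $i$-th pair of opposite edges. Then
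$$
L=21h-6S_1-7S_2-8S_3
$$
is big and does not have a Zariski decomposition.
\end{Theorem}

The volume function is piecewise polynomial on the big cone of a surface \cite{BKS}, and is $C^1$ on the big cone in every dimension \cite{BFJ}, \cite{LM}. It can be transcendental on a fourfold \cite{KLM}, and it can behave wildly at the boundary of the big cone \cite{FLT}. Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa \cite{ELMNP} conjectured that it is real analytic on a large open subset of the big cone. The next theorem shows that this subset cannot be taken to be dense.

\begin{Theorem}\label{ThmC}
Let $\tilde X$ be obtained from $\PP^3$ by blowing up three infinitely near points along each edge of a tetrahedron, away from the vertices. There is a nonempty open subset $U$ of the big cone of $\tilde X$ such that the points at which $\vol$ is not three times differentiable are dense in $U$. In particular, $\vol$ is not real analytic on any nonempty open subset of $U$.
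\end{Theorem}

Taking products with projective spaces gives such examples in every dimension $d\ge 3$.

In each of our threefolds there are four surfaces which meet like the faces of a tetrahedron, along six rational curves with normal bundle $\mathcal O(-2)\oplus\mathcal O(-2)$. The monomial valuations at the four corners unfold to the Farey triangulation of the cone of positive binary quadratic forms. An attempt to make $L$ nef leads to a sequence of flips of this triangulation which never terminates, and the flips follow a path in the tree of solutions of Markov's equation $x^2+y^2+z^2=3xyz$. We prove in Theorem \ref{Main} that
\begin{equation}\label{I2}
\vol(L)=(L^3)+2\sum_{n\ge 1}\left(\frac{x_ny_n}{x_n^2+y_n^2}\right)^2|b_n|^3,
\end{equation}
where $x_n,y_n$ are the Markov numbers along the path and the $b_n$ are explicit linear functions of $L$. Every vertex of the tree contributes a hyperplane along which the third derivative jumps.

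Several of the ingredients are classical. The Farey fan is the fan used to compactify Siegel modular threefolds \cite{HKW}, and it is standard to read normal bundles as an affine structure on a dual complex \cite{GS}. The lengths in Section \ref{SecFan} are Penner's $\lambda$-lengths \cite{Pe}, and their link with Markov numbers goes back to Cohn \cite{Co}. We were guided by Mess's correspondence between equivariant convex functions and measured laminations \cite{Me}, and by the norm of McShane and Rivin \cite{MR}, whose unit ball has a corner in each rational direction. The bracket in Section \ref{SecPhi} is a form of the additive dilogarithm \cite{BE}, \cite{U}. Our proofs do not depend on these papers.

Sections \ref{SecFan} - \ref{SecEnv} are elementary. We describe the flips in Section \ref{SecFan}, find the singularities of the series (\ref{I2}) in Section \ref{SecPhi}, and show in Section \ref{SecEnv} that the limit of the flips is not piecewise linear. In Section \ref{SecVol} we compute volumes. Theorems \ref{ThmB} and \ref{ThmC} are proven in Section \ref{SecP3} and Theorem \ref{ThmA} in Section \ref{SecLoc}.

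All varieties are over $\CC$, and curves are irreducible. We write $\equiv$ for numerical equivalence and $\lambda(M)$ for the length of a module $M$. We put
$$
\Pi=\{(d_1,d_2,d_3)\in\RR^3\mid d_1+d_2+d_3=0\}\quad\mbox{and}\quad o=(\tfrac13,\tfrac13,\tfrac13).
$$

\section{Markov fans}\label{SecFan}

For a primitive vector $u=(p,q)\in\ZZ^2$, let $v(u)=(p^2,pq,q^2)\in\ZZ^3$. We call these vectors {\it cusps}, and denote by $\Omega$ the convex cone which they generate. Its interior is given by $\xi_1\xi_3>\xi_2^2$, $\xi_1>0$, and the cusps lie on its boundary. The cone generated by two cusps $v=v(u)$ and $v'=v(u')$ is a {\it chord}, of {\it length} $|vv'|=|\det(u,u')|$. The cone generated by three cusps is a {\it triangle}. The identities of Vandermonde and Pl\"ucker give
\begin{equation}\label{Van}
|\det(v_1,v_2,v_3)|=|v_1v_2|\,|v_1v_3|\,|v_2v_3|
\end{equation}
and, for four cusps in cyclic order,
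\begin{equation}\label{Pto}
|v_1v_3|\,|v_2v_4|=|v_1v_2|\,|v_3v_4|+|v_2v_3|\,|v_4v_1|.
\end{equation}

The {\it Farey fan} $\mathcal F$ consists of the triangles whose sides all have length one. These triangles tile $\Omega$, their adjacency graph is a tree, and a chord crosses only finitely many of them. If $v_1v_2$ is an edge of $\mathcal F$ and $v_+,v_-$ are the other cusps of the two adjacent triangles, then
\begin{equation}\label{Far}
v_++v_-=2v_1+2v_2.
\end{equation}
The group ${\rm PSL}_2(\ZZ)$ acts linearly on $\ZZ^3$, preserves lengths, and is simply transitive on the oriented edges of $\mathcal F$.

Label $v(u)$ by the class of $u$ in $\PP^1(\mathbb F_3)$, which we identify with $\{0,1,2,3\}$. The four cusps in (\ref{Far}) have distinct labels. Let $\Gamma$ be the kernel of ${\rm PSL}_2(\ZZ)\rightarrow {\rm PSL}_2(\mathbb F_3)\cong A_4$, and let $\Gamma_0$ be the preimage of the subgroup of order four. The group $\Gamma$ is torsion free, and the labels identify $\mathcal F/\Gamma$ with the cone over the boundary of a tetrahedron. Color the edges of the tetrahedron with $1,2,3$ so that opposite edges have the same color, and pull the coloring back to $\mathcal F$. Then $T=\mathcal F$ has the following property.

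\begin{enumerate}
\item[($*$)] $T$ is a tiling of $\Omega$ by triangles, each with sides of three different colors. The group $\Gamma_0$ preserves $T$ and the colors, it is simply transitive on the triangles, and each edge is reversed by an element of $\Gamma_0$.
\end{enumerate}

Suppose that $T$ satisfies ($*$). We call the three color classes of edges the {\it arcs} of $T$. All edges of an arc have the same length. We denote the arcs by $x,y,z$, and use the same letters for their lengths. The two triangles on an edge $v_1v_3$ of $z$ form a quadrilateral $v_1v_2v_3v_4$. The element which reverses $v_1v_3$ exchanges $v_2$ and $v_4$, so the sides belong alternately to $x$ and $y$. Replacing $v_1v_3$ by $v_2v_4$ in all of these quadrilaterals gives a new tiling $T'$ which satisfies ($*$), with arcs $x,y,z'$. We call this the {\it flip} of $z$. By (\ref{Van}), (\ref{Pto}) and Cramer's rule,
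\begin{equation}\label{Ex}
zz'=x^2+y^2\quad\mbox{and}\quad z'(v_1+v_3)=z(v_2+v_4).
\end{equation}

A {\it Markov fan} is a tiling obtained from $\mathcal F$ by a sequence of flips in which no color is used twice in succession. We regard the sequence as part of the data, so the Markov fans are the vertices of a trivalent tree with root $\mathcal F$. A flip is {\it outward} if it moves away from the root.

The quantity $K=(x^2+y^2+z^2)/xyz$ satisfies $z+z'=Kxy$, so it is unchanged by flips and is equal to $3$. In an outward flip we have by induction that $z\le\max\{x,y\}$, and hence
\begin{equation}\label{Grow}
z'\ge 2xy\ge 2\max\{x,y\}\quad\mbox{and}\quad \kappa:=\left(\frac{xy}{x^2+y^2}\right)^2\le\frac{1}{4z^2}.
\end{equation}

A function on $\Omega$ is {\it piecewise linear} if each Farey triangle has a finite rational subdivision on whose closed cones the function is linear. A function $F$ is {\it equivariant} if $F\circ g-F$ is linear for every $g\in\Gamma_0$. To a chord $vv'$ we attach the linear form
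\begin{equation}\label{Nor}
n_{vv'}=\det(v,v',\,\cdot\,)/|vv'|^2.
\end{equation}
We say that $F$ has {\it weight} $b$ along the chord if $F-b\max\{0,n_{vv'}\}$ is linear near its relative interior. If $F$ is linear on the Farey triangles, its weight along the edge in (\ref{Far}) is $F(v_+)+F(v_-)-2F(v_1)-2F(v_2)$.

For $\delta=(d_1,d_2,d_3)\in\RR^3$, let $f_\delta$ be a function which is linear on the Farey triangles and has weight $d_i$ along the edges of color $i$. It is equivariant, and unique up to a linear function. Let $\chi$ be the function which is linear on the Farey triangles and equal to $1$ at all cusps. Its weights are $-2$, so we may choose $f_\delta$ to depend linearly on $\delta$, with $f_o=-\chi/6$.

For a Markov fan $T$, let $\phi_{T,\delta}$ be the function which is linear on the triangles of $T$ and agrees with $f_\delta$ at the cusps. It is equivariant and piecewise linear. Its weights $b_x,b_y,b_z$ along the three arcs are linear forms in $\delta$, which we call the {\it weights of $\delta$ in $T$}. The function $\phi_{T,\delta}$ is convex if and only if they are nonnegative.

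\begin{Lemma}\label{LemFlip} Let $T'$ be the flip of $z$ in $T$, and let $\vartheta=\phi_{T',\delta}-\phi_{T,\delta}$. Then $\vartheta$ vanishes on the sides of the quadrilaterals, and $\vartheta(z'(v_1+v_3))=xy\,b_z$. The weights of $\delta$ in $T'$ are
$$
b'_{z'}=-b_z,\qquad b'_x=b_x+\frac{2x^2}{x^2+y^2}\,b_z,\qquad b'_y=b_y+\frac{2y^2}{x^2+y^2}\,b_z.
$$
\end{Lemma}

\begin{proof} Let $a_i=f_\delta(v_i)$ and $c=z'(v_1+v_3)$. By (\ref{Ex}), $\vartheta(c)=z(a_2+a_4)-z'(a_1+a_3)$. Subtracting a linear function, we may assume that $a_1=a_3=a_4=0$. Since $|n_{v_1v_3}(v_2)|=xy/z$, we get $b_z=za_2/xy=\vartheta(c)/xy$. By symmetry, $b'_{z'}=-b_z$.

Suppose that $v_1v_2$ belongs to $x$. Then $|n_{v_1v_2}(c)|=xyzz'/x^2$, so $\vartheta=\frac{x^2}{zz'}b_z|n_{v_1v_2}|$ on the cone generated by $v_1,v_2,c$. The quadrilateral on the other side of $v_1v_2$ contributes the same amount to the weight. This gives $b'_x$, and similarly $b'_y$.
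\end{proof}

Thus the weights in $T$ are a system of coordinates on $\RR^3$, whose sum is $d_1+d_2+d_3$. Let $p_x,p_y,p_z$ be the dual basis. By Lemma \ref{LemFlip}, a flip of $z$ leaves $p_x$ and $p_y$ unchanged, and
\begin{equation}\label{Rec}
p_{z'}=\frac{2x^2p_x+2y^2p_y}{x^2+y^2}-p_z.
\end{equation}
In particular $\det(p_x,p_y,p_z)=\pm1$.

It is useful to let the lengths vary. Give the arcs of $\mathcal F$ the lengths $e^{r_1},e^{r_2},e^{r_3}$, and define all other lengths by $zz'=x^2+y^2$. The lengths and $K$ become smooth positive functions of $r\in\RR^3$, whose values at $r=0$ are those above. Let $\nabla$ be the gradient at $r=0$. Then (\ref{Rec}) says that $p_x=\nabla\log x$ for every arc $x$. Also $\nabla\log K=-o$. Computing this gradient in the variables of $T$ gives
\begin{equation}\label{bo}
b_z(o)=1-\frac{2z^2}{x^2+y^2+z^2}=\frac{z'-z}{z'+z}.
\end{equation}
For an outward flip, $\frac13\le b_z(o)<1$ by (\ref{Grow}).

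\begin{Definition} For an arc $x$, let $\ell_x=p_x-o=\nabla\log(Kx)\in\Pi$. The rays $\RR_{\ge0}\ell_x$ are the Markov rays. A vector $\delta\in\Pi$ is generic if it lies on no Markov ray. The sector of an outward flip which keeps the arcs $x$ and $y$ is the cone generated by $\ell_x$ and $\ell_y$.
\end{Definition}

The sectors of the three flips of $\mathcal F$ cover $\Pi$, and each has angle $2\pi/3$. For an outward flip, expand $o$ in the basis $p_x,p_y,p_{z'}$ by (\ref{bo}). This gives
\begin{equation}\label{Split}
\ell_{z'}=\frac{z'^2+y^2-x^2}{z'^2-x^2-y^2}\,\ell_x+\frac{z'^2+x^2-y^2}{z'^2-x^2-y^2}\,\ell_y.
\end{equation}
Both coefficients are greater than $1$. So the ray of $\ell_{z'}$ divides the sector into the sectors of the next two outward flips.

It follows that a generic $\delta$ determines an infinite sequence of outward flips $\mathcal F=T_0,T_1,T_2,\ldots$ whose sectors contain $\delta$ in their interiors. We call it the {\it path} of $\delta$. Suppose that the $n$-th flip keeps $x_n,y_n$ and replaces $z_n$. Let $\kappa_n$ be its constant (\ref{Grow}), and let $b_n$ be the weight of $z_n$ in $T_{n-1}$. Write $\delta=\alpha_n\ell_{x_n}+\beta_n\ell_{y_n}$ and $\rho_n=\alpha_n+\beta_n$. Since $b_n(p_{x_n})=b_n(p_{y_n})=0$,
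\begin{equation}\label{bn}
b_n(\delta+\epsilon o)=(\epsilon-\rho_n)\,b_n(o).
\end{equation}

\begin{Lemma}\label{LemPath} The Markov rays are dense in $\Pi$. If $\delta$ is generic, then $x_n,y_n\rightarrow\infty$ and $\rho_n$ decreases to $0$. If $\epsilon>0$ and $k$ is the number of $n$ with $\rho_n>\epsilon$, then the weights of $\delta+\epsilon o$ in $T_k$ are nonnegative, and at most one of them is zero.
\end{Lemma}

\begin{proof} On each of the first three sectors, let $\|\cdot\|$ be the linear form which is $1$ at the two generators. By (\ref{Split}), $\|\ell_{z'}\|>\|\ell_x\|+\|\ell_y\|$. On the other hand $|\det(o,\ell_x,\ell_y)|=b_z(o)<1$. So the angles of the sectors tend to zero along every outward path, which proves density.

If $\delta$ is generic, it follows that no arc belongs to all of the $T_n$. Hence the lengths of $x_n$ and $y_n$ and the norms of $\ell_{x_n}$ and $\ell_{y_n}$ tend to infinity, and $\rho_n\rightarrow 0$. The $\rho_n$ decrease by (\ref{Split}).

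If $k\ge1$, then $\rho_k>\epsilon\ge\rho_{k+1}$. So $\delta/\epsilon$ lies beyond the segment $[\ell_{x_k},\ell_{y_k}]$, and in the convex hull of $0,\ell_{x_{k+1}},\ell_{y_{k+1}}$. It is therefore in the convex hull of the three vectors $\ell$ of $T_k$. The same conclusion holds if $k=0$. Thus $\delta+\epsilon o$ is a nonnegative combination of the three vectors $p$ of $T_k$. If two weights were zero, $\delta$ would be on a Markov ray.
\end{proof}

\begin{Lemma}\label{Lem3} If the entries of $\delta\in\Pi\cap\ZZ^3$ are not all congruent modulo $3$, then $\delta$ is generic.
\end{Lemma}

\begin{proof} Let $w_x=\nabla(Kx)=3x\,\ell_x$. For the arcs of $\mathcal F$, $w_x$ is a permutation of $(2,-1,-1)$. The identity $Kz'=(Kx)(Ky)-Kz$ gives $w_{z'}=3x\,w_y+3y\,w_x-w_z$. So every $w_x$ is integral and congruent to $\pm(1,1,1)$ modulo $3$. The entries of an integral vector proportional to $w_x$ are then all congruent.
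\end{proof}

\section{A function which is nowhere smooth}\label{SecPhi}

Define a cubic form $V_T$ on $\RR^3$ for each Markov fan $T$ by
\begin{equation}\label{VT}
V_{\mathcal F}=0\quad\mbox{and}\quad V_{T'}=V_T-2\kappa\, b_z^3,
\end{equation}
where $T'$ is the flip of $z$ in $T$. Since $b'_{z'}=-b_z$, this holds for flips in both directions. For generic $\delta\in\Pi$, with path $\{T_n\}$, put
\begin{equation}\label{Phi}
\Phi(\delta)=\lim_{n\rightarrow\infty}V_{T_n}(\delta)=2\sum_{n\ge1}\kappa_n|b_n(\delta)|^3.
\end{equation}
The series converges by (\ref{Grow}) and (\ref{bn}), since the arcs $z_n$ are distinct and the length of the newest arc at least doubles at each step. The function $\Phi$ is positively homogeneous of degree three.

\begin{Proposition}\label{PropJump} Let $s$ be an arc. Define $\theta>0$ by $2\cosh\theta=3s$, and let $\omega(\delta)=\coth\theta\cdot\det(o,\ell_s,\delta)$. There is a cubic form $Q$ on $\Pi$ such that
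$$
\Phi(\delta)=Q(\delta)+\frac12\left(\frac1{\sinh^2\theta}+\frac1{\cosh^2\theta}\right)|\omega(\delta)|^3+o(|\omega(\delta)|^3)
$$
as $\delta$ tends to $\ell_s$ through generic vectors.
\end{Proposition}

\begin{proof} In this proof we index the Markov fans which contain $s$ by $n\in\ZZ$. Let $W_n$ have arcs $s,y_n,y_{n+1}$. By (\ref{Rec}), we can choose the direction of the indexing so that $\det(p_s,p_{y_n},p_{y_{n+1}})=1$ for all $n$. As functions of $r$, the lengths satisfy
$$
y_{n-1}+y_{n+1}=Ks\,y_n\quad\mbox{and}\quad y_{n-1}y_{n+1}=y_n^2+s^2.
$$
Extend $\theta$ to a function of $r$ by $2\cosh\theta=Ks$. Solving the recurrence gives a smooth function $\eta$ of $r$ such that
\begin{equation}\label{Yn}
Y_n:=\log\frac{y_n}{s}=\log\frac{\cosh(n\theta+\eta)}{\sinh\theta}.
\end{equation}
For $\delta\in\Pi$, let primes denote derivatives at $t=0$ along the line $r=t(\delta\times o)$. For any two arcs,
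\begin{equation}\label{Der}
\det(p_x,p_y,\delta)=\det(o,\ell_y-\ell_x,\delta)=(\log(y/x))'.
\end{equation}
Similarly $\theta'=\omega(\delta)$.

Step 1). We compare the two ends of the sequence $W_n$. The weight of $y_{n+1}$ in $W_n$ is $Y_n'$, by (\ref{Der}). Let $Z=y_n^2/(y_n^2+s^2)$. Then (\ref{VT}) says that
$$
V_{W_n}(\delta)-V_{W_{n-1}}(\delta)=2Z(1-Z)(Y_n')^3=\frac{(Z')^3}{4Z^2(1-Z)^2}.
$$
By (\ref{Yn}), this is $O(|n|^3e^{-2|n|\theta})$, uniformly for bounded $\delta$. So the cubic forms $V_\pm=\lim_{n\rightarrow\pm\infty}V_{W_n}$ exist on $\Pi$.

Put $\{F,G\}=F''G'-F'G''$. Differentiating shows that
$$
\{\log Z,\log(1-Z)\}=\frac{(Z')^3}{Z^2(1-Z)^2}.
$$
Here $\log Z=2Y_n-Y_{n-1}-Y_{n+1}$ and $\log(1-Z)=-Y_{n-1}-Y_{n+1}$. Hence
$$
V_{W_n}(\delta)-V_{W_{n-1}}(\delta)=-\tfrac12\left(\{Y_n,Y_{n+1}\}-\{Y_{n-1},Y_n\}\right).
$$
As $n\rightarrow\pm\infty$, the function $Y_n$ differs from $\pm(n\theta+\eta)-\log(2\sinh\theta)$ by a term which is exponentially small together with its first two derivatives. Since $\{\log\sinh\theta,\theta\}=-(\theta')^3/\sinh^2\theta$, we have
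$$
\lim_{n\rightarrow\pm\infty}\{Y_n,Y_{n+1}\}=\{\eta,\theta\}\pm\frac{(\theta')^3}{\sinh^2\theta}.
$$
The sum telescopes, and we obtain
\begin{equation}\label{Jump}
V_+-V_-=-\frac{\omega^3}{\sinh^2\theta}.
\end{equation}

Step 2). We follow the path of $\delta$. By (\ref{bo}),
$$
\det(o,\ell_s,\ell_{y_n})=\frac{y_{n-1}-y_{n+1}}{y_{n-1}+y_{n+1}}.
$$
So the sectors generated by $\ell_s$ and $\ell_{y_n}$ lie on the side $\omega\le0$ for $n\gg0$, and on the side $\omega\ge0$ for $n\ll0$. Suppose that $\delta$ is generic and close to $\ell_s$, with $\omega(\delta)<0$. Then $\delta$ lies between the rays of $\ell_{y_N}$ and $\ell_{y_{N+1}}$ for some $N$, and $N\rightarrow\infty$ as $\delta\rightarrow\ell_s$. The determinant above is bounded away from zero for large $n$, and $\ell_{y_n}=O(n)$ by (\ref{Yn}). Thus $|\omega(\delta)|$ is at least a positive constant times $1/N$. Terms which are exponentially small in $N$ are therefore $o(|\omega(\delta)|^3)$.

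The path of $\delta$ passes through $W_N$, and its next step is the flip of $s$. Up to exponentially small errors, we have $V_{W_N}(\delta)=V_+(\delta)$, the weight of $s$ in $W_N$ is $(Y_{N+1}-Y_N)'=\omega(\delta)$, and the constant $\kappa$ of this flip is $1/(4\cosh^2\theta)$. All later flips replace distinct arcs of length at least $y_N$. By (\ref{Grow}) and (\ref{bn}), their total contribution to (\ref{Phi}) is $O(y_N^{-2})$, which is exponentially small. Hence
$$
\Phi(\delta)=V_+(\delta)+\frac{|\omega(\delta)|^3}{2\cosh^2\theta}+o(|\omega(\delta)|^3).
$$
If $\omega(\delta)>0$, the same holds with $V_-$ in place of $V_+$. By (\ref{Jump}), the proposition holds with $Q=\frac12(V_++V_-)$.
\end{proof}

A function of one variable which is three times differentiable at a point has a Taylor expansion of order three there. So no extension of $\Phi$ to $\Pi$ is three times differentiable at a nonzero point of a Markov ray.

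\section{Convex envelopes}\label{SecEnv}

For $\delta\in\RR^3$, let $\phi_\delta$ be the supremum on $\Omega$ of all linear functions $m$ such that $m\le f_\delta$ at every cusp. It is convex, and $\phi_{\delta+\delta'}\ge\phi_\delta+\phi_{\delta'}$. A convex piecewise linear function is the supremum of its linear pieces. So if the weights of $\delta$ in $T$ are nonnegative, then $\phi_\delta=\phi_{T,\delta}$. If $\delta\in\Pi$ is generic, then by Lemma \ref{LemPath}, $\phi_{\delta+\epsilon o}$ is of this form for all $\epsilon>0$. Also
\begin{equation}\label{Lim}
\phi_\delta-\tfrac{\epsilon}{6}\chi\le\phi_{\delta+\epsilon o}\le\phi_\delta.
\end{equation}
Thus $\phi_\delta$ is finite and equivariant, is the limit of $\phi_{\delta+\epsilon o}$, and agrees with $f_\delta$ at the cusps.

Put $\gamma(\delta)=\frac12\max\{0,-d_1,-d_2,-d_3\}$. For a cusp $v$, let $\chi_v$ be linear on the Farey triangles, equal to $1$ at $v$ and to $0$ at the other cusps.

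\begin{Lemma}\label{LemBound} Suppose that the weights of $\delta\in\RR^3$ in $T$ are nonnegative. Let $\psi=f_\delta-\phi_{T,\delta}$ and $\gamma=\gamma(\delta)$. Then $0\le\psi\le\gamma\chi$, and $\psi\le4\gamma(\chi-\chi_v)$ on every Farey triangle which contains the cusp $v$.
\end{Lemma}

\begin{proof} On a Farey triangle, $\psi$ is concave and vanishes at the cusps, so $\psi\ge0$. The function $f_\delta-\gamma\chi$ is convex and is at most $f_\delta$ at the cusps. So it is at most $\phi_\delta$, which gives $\psi\le\gamma\chi$.

For the last inequality we use ${\rm PSL}_2(\ZZ)$ to choose coordinates with $v=(1,0,0)$. Let $w$ be a point with $\chi(w)=1$ on the side opposite to $v$ of a Farey triangle. Then $w=(\xi_1,\xi_2,1)$ with $\xi_1\ge\xi_2^2$. We must show that $\psi(w+\alpha v)\le4\gamma$ for all $\alpha\ge0$.

Consider a triangle of $T$ at $v$, with other cusps $v(p,q)$ and $v(p',q')$. Its sides have lengths $x=|q|$, $y=|q'|$ and $z$, so $|p/q-p'/q'|=z/xy<3$. Hence $\xi_1-\xi_2^2<\frac94$ on the intersection of the side opposite to $v$ with the plane $\xi_3=1$. The triangles of $T$ at $v$ are permuted by the stabilizer of $v$ in $\Gamma$, so they cover the region $\xi_1-\xi_2^2\ge\frac94$ of this plane.

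It follows that $\psi(w+\alpha v)$ is constant for $\alpha\ge\frac94$, because $\psi(v)=0$. This function of $\alpha$ is concave, so it is at most $\psi(w+\frac94v)\le\frac{13}{4}\gamma$.
\end{proof}

\begin{Proposition}\label{PropPL} If $\delta\in\Pi$ is generic, then $\phi_\delta$ is not piecewise linear.
\end{Proposition}

\begin{proof} We begin with a remark. Let $v=(1,0,0)$ and let $\Gamma_v$ be its stabilizer in $\Gamma$. This group preserves $\xi_3$ and $\xi_1\xi_3-\xi_2^2$, and on the plane $\xi_3=1$ its generator translates $\xi_2$ by $3$. Suppose that $F$ is equivariant and piecewise linear, and agrees with $f_{(d_1,d_2,d_3)}$ at the cusps. When $\xi_1-\xi_2^2$ is large,
$$
F(\xi_1,\xi_2,1)=F(v)\,\xi_1+\overline F(\xi_2)
$$
for a piecewise affine function $\overline F$ on $\RR$. We claim that
\begin{equation}\label{Bend}
\mbox{the slope of $\overline F$ increases by $d_1+d_2+d_3$ when $\xi_2$ increases by $3$.}
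\end{equation}
This holds for $f_{(d_1,d_2,d_3)}$, since three consecutive Farey edges at $v$ have different colors. The difference of the two functions is $\Gamma$-invariant and vanishes at $v$, so it contributes a periodic function to $\overline F$. This proves (\ref{Bend}).

Suppose now that $\phi=\phi_\delta$ is piecewise linear. Choose a $\Gamma$-invariant subdivision of $\mathcal F$ on whose cones $\phi$ is linear. It has finitely many cones modulo $\Gamma$.

Step 1). We show that $\phi$ is linear on some chord. The function $\overline\phi$ is convex, so it is affine by (\ref{Bend}). Thus there is a linear function $m$ such that $\phi=m$ on the part of the plane $\xi_3=1$ where $\xi_1-\xi_2^2$ is large. We have $m\le\phi$ by convexity, and $\phi-m$ is $\Gamma_v$-invariant.

Let $\mathcal U$ be the set of three dimensional cones of the subdivision on which $\phi=m$. The convex set $\{\phi=m\}$ lies in the closure of their union. It is enough to show that one of them contains a cusp other than $v$. Suppose not. If $g\in\Gamma$ carries one member of $\mathcal U$ to another, then the linear function $(\phi-m)\circ g-(\phi-m)$ is zero. So $g$ permutes $\mathcal U$, and hence fixes $v$. Thus $\mathcal U$ is finite modulo $\Gamma_v$. Consequently there is $\eta>0$ such that $\xi_1-\xi_2^2\ge2\eta$ at all points of the plane $\xi_3=1$ where $\phi=m$.

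The parabola $\xi_1-\xi_2^2=\eta$ in this plane is compact modulo $\Gamma_v$, so on it $\phi-m\ge\eta'$ for some $\eta'>0$. By convexity in the direction of $v$, the same bound holds at all points of $\Omega$ in this plane with $\xi_1-\xi_2^2\le\eta$. So $m+\eta'\xi_3\le f_\delta$ at every cusp. Then $m+\eta'\xi_3\le\phi$ by the definition of $\phi$, which is a contradiction.

Step 2). Among the chords on which $\phi$ is linear, choose one, $v_1v_2$, of minimal length $\mu$. No two chords in its $\Gamma_0$-orbit cross. For if two of them did, a linear function supporting $\phi$ at their crossing would agree with $\phi$ on both, and so on the quadrilateral which they span. The four sides would have length at least $\mu$, and (\ref{Pto}) would give $\mu^2\ge2\mu^2$.

Each Farey triangle is crossed by finitely many chords of the orbit. So there is a convex equivariant piecewise linear function $F$ which has weight $1$ along these chords and is linear on each of the complementary regions. After adding a linear function, $F$ agrees at the cusps with $f_{\delta'}$ for some $\delta'\in\RR^3$. Write $\delta'=\delta''+\epsilon o$ with $\delta''\in\Pi$. The group $\Gamma_0$ is transitive on the cusps, so some chord of the orbit ends at $v$. Hence $\epsilon>0$ by (\ref{Bend}).

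We have $F\le\phi_{\delta'}$, and $F$ is linear on $v_1v_2$. So for all $t\ge0$,
$$
\phi_{\delta'+t\delta}(v_1+v_2)\ge F(v_1+v_2)+t\phi(v_1+v_2)=f_{\delta'+t\delta}(v_1)+f_{\delta'+t\delta}(v_2).
$$
Therefore the convex function $\phi_{\delta'+t\delta}$ is linear on $v_1v_2$.

Step 3). By Lemma \ref{LemPath}, there is an $n$ such that $x_n,y_n>\mu$ on the path of $\delta$. For all but countably many large $t$, the vector $\delta''+t\delta$ is generic, its path begins with the same $n+1$ flips, and its number $\rho_{n+1}$ exceeds $\epsilon$. By Lemma \ref{LemPath}, $\phi_{\delta'+t\delta}=\phi_{T,\delta'+t\delta}$ for a fan $T$ on this path at distance at least $n+1$ from the root, and at least two of the three weights are positive. The domains of linearity of this function are triangles of $T$ or quadrilaterals of one flip. So $v_1v_2$ is an edge of $T$ or of a flip of $T$. All of these edges have length greater than $\mu$, by (\ref{Grow}). This contradiction proves the proposition.
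\end{proof}

\section{Volumes on threefolds}\label{SecVol}

Let $L$ be a big $\RR$-Cartier divisor on a normal projective threefold $Y$, and let $w$ be a divisorial valuation. The asymptotic order $\sigma_w(L)$ is the infimum of $w(D)$ over the effective divisors $D$ which are $\RR$-linearly equivalent to $L$. We will use the following facts.

\begin{enumerate}
\item[a)] $\vol$ and $\sigma_w$ are numerical invariants, are continuous on the big cone, and are unchanged by birational pullback. If $P$ is nef and big, then $\vol(P)=(P^3)$ and $\sigma_w(P)=0$ (\cite[Section 2.2]{La} and \cite[Section III.1]{N}).
\item[b)] $\vol(L)$ is the supremum of $(A^3)$ over all expressions of a birational pullback of the class of $L$ as the sum of a nef class $A$ and an effective class (Fujita's theorem, \cite[Theorem 11.4.4]{La}).
\item[c)] $(P^2\cdot A)^3\ge(P^3)^2(A^3)$ for nef $P$ and $A$ (the Khovanskii-Teissier inequality, \cite[Theorem 1.6.1]{La}).
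\item[d)] If $Y$ is smooth, $N$ is effective and $\vol(L-N)=\vol(L)$, then $w(N)\le\sigma_w(L)$ for every prime divisor $w$ on $Y$ (\cite[Theorem A]{FKL}).
\end{enumerate}

\begin{Lemma}\label{LemZar} Suppose that a birational pullback of $L$ is $P+N$, where $P$ is nef, $(P^3)>0$ and $N$ is effective.
\begin{enumerate}
\item[1)] If $(P^2\cdot N)=0$, then $\vol(L)=(P^3)$.
\item[2)] If $\vol(L)=(P^3)$, then $\sigma_w(L)=w(N)$ for every divisorial valuation $w$.
\end{enumerate}
\end{Lemma}

\begin{proof} For $A$ as in b) we have $(P^2\cdot A)\le(P^2\cdot L)=(P^3)$, so $(A^3)\le(P^3)$ by c). This proves 1). For 2), apply d) on a smooth model on which $w$ is a divisor. The opposite inequality holds since $\sigma_w(P)=0$.
\end{proof}

\begin{Definition} A Farey tetrahedron on $Y$ is a sum $\Delta=E_0+E_1+E_2+E_3$ of $\QQ$-Cartier prime divisors with the following properties. The intersections $C_{ab}=E_a\cap E_b$ are smooth rational curves, and the four triple intersections are four distinct points. Along the union $C$ of the $C_{ab}$, the threefold $Y$ is smooth and $\Delta$ has simple normal crossings. Finally, $(E_a\cdot C_{ab})=-2$ for all $a\ne b$.
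\end{Definition}

Fix such a $\Delta$. Let $F_a=\sum_{b\ne a}C_{ab}$, the restriction of $\Delta-E_a$ to $E_a$. Since $(E_c\cdot C_{ab})=1$ for $c\ne a,b$, we have
\begin{equation}\label{EF}
(E_a\cdot F_a)=-6\quad\mbox{and}\quad(E_b\cdot F_a)=0\mbox{ for }b\ne a.
\end{equation}
In particular $F_a$ has degree zero on its components, so it is nef on $E_a$.

An $\RR$-Cartier divisor $L$ is {\it symmetric} if it has the same degree on opposite edges $C_{ab}$ and $C_{cd}$. We then let $\delta(L)\in\RR^3$ be the vector of these three degrees. For instance $\delta(-\Delta)=6o$. We say that $L$ is {\it balanced} if $(L\cdot F_a)=0$ for all $a$. This holds if and only if $L$ is symmetric and $\delta(L)\in\Pi$. By (\ref{EF}), every divisor is uniquely the sum of a balanced divisor and a combination of the $E_a$.

The cone complex of $\Delta$ is $\mathcal F/\Gamma$. So a point $w\in\Omega\cap\ZZ^3$ determines a monomial valuation at one of the four triple points, which we also denote by $w$. Let $\pi:Y'\rightarrow Y$ be a sequence of blowups of double curves and triple points of $\Delta$ and of its successive preimages. It corresponds to a $\Gamma$-invariant subdivision $\mathcal F'$ of $\mathcal F$ into unimodular cones. Every $\Gamma$-invariant rational subdivision with finitely many cones in each triangle is refined by such an $\mathcal F'$ \cite{DP}.

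The components $E_w$ of $\pi^{-1}(\Delta)$ correspond to the $\Gamma$-orbits of primitive generators $w$ of rays of $\mathcal F'$. The double curves $C_\tau$ correspond to the orbits of two dimensional cones $\tau$. If $w$ is not a cusp, then $E_w$ is a toric surface whose toric boundary is the union of its double curves. Indeed, it first appears as $\PP^2$ or as the projectivization of a split normal bundle on $\PP^1$, and is afterwards blown up only at nodes of the boundary.

For a $\Gamma$-invariant function $\psi$ which is linear on the cones of $\mathcal F'$, put $D_\psi=\sum\psi(w)E_w$, where the sum is over orbits. Then $D_\chi=\pi^*\Delta$, and $w(D_\psi)=\psi(w)$ for all $w\in\Omega\cap\ZZ^3$.

\begin{Lemma}\label{LemDeg} Let $L$ be symmetric, and put $P=\pi^*L-D_\psi$ and $\phi=f_{\delta(L)}-\psi$. Let $\tau$ be a cone of $\mathcal F'$ with generators $w_1,w_2$, and let $w_+,w_-$ be the other generators of the two adjacent cones. Write $w_++w_-+\alpha_1w_1+\alpha_2w_2=0$. Then $(E_{w_i}\cdot C_\tau)=\alpha_i$ and
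$$
(P\cdot C_\tau)=\phi(w_+)+\phi(w_-)+\alpha_1\phi(w_1)+\alpha_2\phi(w_2).
$$
\end{Lemma}

\begin{proof} The cone $\tau$ lies in one or two Farey triangles, whose cusps have distinct labels. Let $m$ be a linear function. Let $c_a$ be its value at the cusp with label $a$ of these triangles, and let $c_a=0$ if there is no such cusp. The divisor $\sum c_a\pi^*E_a$ has degree zero on $C_\tau$. This is clear if $\pi(C_\tau)$ is a point, and otherwise it follows from (\ref{Far}) and the numbers $(E_c\cdot C_{ab})$. Since $(E_{w_\pm}\cdot C_\tau)=1$, we get
$$
m(w_+)+m(w_-)+(E_{w_1}\cdot C_\tau)\,m(w_1)+(E_{w_2}\cdot C_\tau)\,m(w_2)=0.
$$
This gives $(E_{w_i}\cdot C_\tau)=\alpha_i$, and so the formula for the contribution of $\psi$.

If $\tau$ does not lie in a Farey edge, then $\pi^*L$ and $f_{\delta(L)}$ both contribute zero. Otherwise $C_\tau$ maps isomorphically to some $C_{ab}$, and both contribute $(L\cdot C_{ab})$.
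\end{proof}

These are the formulas of toric geometry. A smooth complete toric surface is determined by the self intersections of its boundary curves, and a numerical class on it by its degrees on these curves. So if $w$ is not a cusp, $E_w$ is the toric surface of the star of $w$ in $\ZZ^3/\ZZ w$, and $P|_{E_w}$ is the toric class given by $\phi$ near $w$. In particular, it is nef if $\phi$ is convex.

Suppose further that near $w$ two such functions are $b\max\{0,n\}$ and $b'\max\{0,n'\}$ up to linear functions, where $n,n'$ are rational linear forms which vanish at $w$. Then the corresponding divisors satisfy
\begin{equation}\label{Area}
(P\cdot P'\cdot E_w)=bb'|c|,\quad\mbox{where }n\times n'=cw,
\end{equation}
since $|c|$ is the area of the parallelogram spanned by $n$ and $n'$ in the lattice $w^\perp$.

For a symmetric $L$ with $\delta=\delta(L)$ and a Markov fan $T$, choose $\mathcal F'$ which refines $T$. Put $\psi_T=f_\delta-\phi_{T,\delta}$ and
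$$
P_T=\pi^*L-D_{\psi_T}.
$$
The function $\psi_T$ is $\Gamma$-invariant and vanishes at the cusps.

\begin{Lemma}\label{LemCube} We have $(P_T^2\cdot D_{\psi_T})=0$ and $(P_T^3)=(L^3)+V_T(\delta)$.
\end{Lemma}

\begin{proof} Near a point $w$ which is not a cusp, $\phi_{T,\delta}$ bends along at most one plane. So $(P_T^2\cdot E_w)=0$ by (\ref{Area}). This proves the first formula.

The second holds for $T=\mathcal F$. Let $T'$ be the flip of $z$ in $T$, and use the notation of Lemma \ref{LemFlip}. On a common refinement $P_{T'}-P_T=D_\vartheta$, so
$$
(P_{T'}^3)-(P_T^3)=\sum_w\vartheta(w)\left((P_T^2+P_TP_{T'}+P_{T'}^2)\cdot E_w\right).
$$
By (\ref{Area}), $w$ contributes only if it lies on both diagonals of a quadrilateral. There are two orbits of such $w$, since $[\Gamma_0:\Gamma]=4$ and the stabilizer of a quadrilateral in $\Gamma_0$ has order two. By (\ref{Van}) and (\ref{Nor}),
$$
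n_{v_1v_3}\times n_{v_2v_4}=\pm\frac{xy}{(zz')^2}\;z'(v_1+v_3).
$$
The weights along the two diagonals are $b_z$ and $-b_z$. So by Lemma \ref{LemFlip} each orbit contributes $-b_z^2\cdot\frac{xy}{(zz')^2}\cdot xy\,b_z=-\kappa b_z^3$. This is the recursion (\ref{VT}).
\end{proof}

\begin{Definition} A symmetric divisor $L$ is large if, with $\gamma=\gamma(\delta(L))$,
\begin{enumerate}
\item[i)] $((L-\gamma\Delta)\cdot Z)\ge0$ for every curve $Z\not\subset\Delta$, and
\item[ii)] $((L|_{E_a}-4\gamma F_a)\cdot Z)\ge0$ for every $a$ and every curve $Z\subset E_a$ with $Z\not\subset C$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{LemNef} If $L$ is large and the weights of $\delta(L)$ in $T$ are nonnegative, then $P_T$ is nef.
\end{Lemma}

\begin{proof} The function $\phi_{T,\delta}$ is convex. So $P_T$ is nonnegative on the double curves and on all curves in the exceptional divisors of $\pi$. Any other curve $Z'$ is the strict transform of a curve $Z\not\subset C$. We apply Lemma \ref{LemBound}.

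If $Z\not\subset\Delta$, then $\gamma\pi^*\Delta-D_{\psi_T}$ is effective and does not contain $Z'$. So $(P_T\cdot Z')\ge((L-\gamma\Delta)\cdot Z)\ge0$.

If $Z\subset E_a$, then $4\gamma\pi^*(\Delta-E_a)-D_{\psi_T}$ is effective near the strict transform of $E_a$, and its support does not contain $Z'$. So $(P_T\cdot Z')\ge0$ by ii).
\end{proof}

\begin{Theorem}\label{Main} Let $\Delta$ be a Farey tetrahedron on a normal projective threefold $Y$. Let $L$ be a balanced $\RR$-Cartier divisor such that $(L^3)>0$, $\delta=\delta(L)$ is generic, and $L-\epsilon\Delta$ is large for all small $\epsilon>0$. Let $t_0,\ldots,t_3\ge0$. Then $L+\sum t_aE_a$ is big,
$$
\vol\left(L+\sum t_aE_a\right)=(L^3)+\Phi(\delta),
$$
and $L+\sum t_aE_a$ does not have a Zariski decomposition.
\end{Theorem}

\begin{proof} Suppose that $\sum s_aE_a+D$ is an effective divisor which is $\RR$-linearly equivalent to $L+\sum t_aE_a$, and that $D$ contains no $E_a$. Since $F_a$ is nef on $E_a$, (\ref{EF}) gives $0\le(D\cdot F_a)=6(s_a-t_a)$. So every such divisor contains $\sum t_aE_a$. Adding $\sum t_aE_a$ to $L$ thus leaves the volume unchanged, and increases $\sigma_w$ by the piecewise linear function $w(\sum t_aE_a)$. It is therefore enough to compute $\vol(L)$ and to study $\sigma_w(L)$.

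Let $L_\epsilon=L-\epsilon\Delta$, so that $\delta(L_\epsilon)=\delta+6\epsilon o$. By Lemma \ref{LemPath}, the weights of this vector are nonnegative in a fan $T=T_k$ on the path of $\delta$. For small $\epsilon$, the divisor $P_T$ of $L_\epsilon$ is nef by Lemma \ref{LemNef}, and $D_{\psi_T}$ is effective. By Lemma \ref{LemCube} and (\ref{bn}),
$$
(P_T^3)=(L_\epsilon^3)+2\sum_{\rho_n>6\epsilon}\kappa_n\,b_n(o)^3(\rho_n-6\epsilon)^3>0.
$$
By Lemmas \ref{LemZar} and \ref{LemCube}, this number is $\vol(L_\epsilon)$, and $\sigma_w(L_\epsilon)=\psi_T(w)$ for $w\in\Omega\cap\ZZ^3$. Let $\epsilon\rightarrow0$. The sum increases to $\Phi(\delta)$, so $\vol(L)=(L^3)+\Phi(\delta)>0$. By (\ref{Lim}),
\begin{equation}\label{Sig}
\sigma_w(L)=f_\delta(w)-\phi_\delta(w)\quad\mbox{for all }w\in\Omega\cap\ZZ^3.
\end{equation}

Suppose that $L+\sum t_aE_a$ has a Zariski decomposition $P+N$. Then its asymptotic orders are $w(N)$, by Lemma \ref{LemZar}. Near a triple point of $Y$, the divisor $N$ is a real combination of divisors cut out by ideals $J$ of the local ring of that point. On the cone of monomial valuations, $w(J)$ is the minimum of finitely many integral linear forms. So $w(N)$ is a piecewise linear function of $w$. The convex function $\phi_\delta$ is continuous on the interior of $\Omega$, so (\ref{Sig}) shows that it is piecewise linear. This contradicts Proposition \ref{PropPL}.
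\end{proof}

\section{Blowups of projective space}\label{SecP3}

On each edge $e$ of the coordinate tetrahedron of $\PP^3$, choose a subscheme $Z_e$ of length three which avoids the vertices. Let $X$ be the blowup of their union. Let $h$ be the pullback of a plane, and let $S_e$ be the exceptional Cartier divisor over $Z_e$.

Locally, $Z_e$ has the ideal $(\xi_1,\xi_2,g(\xi_3))$, where $\xi_1,\xi_2$ define the two faces through $e$. The chart of $X$ in which $g$ generates this ideal is smooth, with coordinates $\xi_1/g,\xi_2/g,\xi_3$, and it contains the strict transform $C_e$ of $e$. The other charts are hypersurfaces which are smooth in codimension one. So $X$ is normal.

The strict transform of the $a$-th face is $E_a\sim h-\sum_{e\subset E_a}S_e$. Since $(S_e\cdot C_e)=3$, we have $(E_a\cdot C_{ab})=-2$. Thus
$$
\Delta=\sum E_a\sim 4h-2\sum S_e
$$
is a Farey tetrahedron. Let $S_i$ be the sum of the two $S_e$ of color $i$.

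\begin{Lemma}\label{LemP3} Let $L=kh-m_1S_1-m_2S_2-m_3S_3$. Then
$$
\delta(L)=(k-3m_1,k-3m_2,k-3m_3)\quad\mbox{and}\quad(L^3)=k^3-6(m_1^3+m_2^3+m_3^3).
$$
The divisor $L$ is large if $\min m_i\ge4\gamma(\delta(L))$, $k\ge2\max m_i$ and $k\ge m_1+m_2+m_3$.
\end{Lemma}

\begin{proof} The formulas follow from $(S_e\cdot C_e)=(S_e^3)=3$. Let $\gamma=\gamma(\delta(L))$ and $M=\max m_i$. We have
$$
\begin{array}{lll}
L-\gamma\Delta&\equiv&(k-4\gamma)h-\sum(m_i-2\gamma)S_i\\
&\equiv&(k-2M)h+(\frac M2-\gamma)\Delta+\sum(M-m_i)S_i.
\end{array}
$$
The first expression is nonnegative on curves in the $S_e$. The second is nonnegative on curves which lie neither in $\Delta$ nor in any $S_e$. This proves i).

On $E_a$ we have $C_e\equiv h-S_e$ for each of the three edges, so
$$
L|_{E_a}\equiv(k-m_1-m_2-m_3)h+\sum_{e\subset E_a}m_eC_e,
$$
where $m_e=m_i$ if $e$ has color $i$. This proves ii).
\end{proof}

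\begin{proof}[Proof of Theorem \ref{ThmB}] Take the $Z_e$ to be reduced. The divisor $L$ is balanced, with $\delta(L)=(3,0,-3)$ and $(L^3)=2835$. The vector $(1,0,-1)$ is generic by Lemma \ref{Lem3}. For $L-\epsilon\Delta$ we have $k=21-4\epsilon$, the $m_i$ are $6-2\epsilon$, $7-2\epsilon$, $8-2\epsilon$, and $\gamma=\frac32-\epsilon$. The inequalities of Lemma \ref{LemP3} hold, so Theorem \ref{Main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}] Take each $Z_e$ to be supported at one point. The class group of $X$ is generated by $h$ and the six irreducible exceptional divisors. So $X$ is $\QQ$-factorial, and $h$ and the $S_e$ are a basis of $N^1(X)_\RR$.

The balanced classes are those of Lemma \ref{LemP3} with $k=m_1+m_2+m_3$. The map $\delta$ sends this three dimensional space onto $\Pi$. Let $B$ be a small neighborhood of $3h-S_1-S_2-S_3$ in this space. For $L\in B$ we have $(L^3)>0$, and $L-\epsilon\Delta$ is large for small $\epsilon>0$ by Lemma \ref{LemP3}.

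The ideal $(\xi_1,\xi_2,\xi_3^3)$ becomes principal after three blowups along the edge, so there is a birational morphism $\mu:\tilde X\rightarrow X$. Let $G_j$ be its exceptional prime divisors. Since $X$ is $\QQ$-factorial, the classes
$$
\mu^*\left(L+\sum t_aE_a\right)+\sum c_jG_j\quad\mbox{with $L\in B$, $t_a>0$ and $c_j>0$}
$$
form an open subset $U$ of $N^1(\tilde X)_\RR$, and $L$ is a linear function on $U$. All of these classes are big, since $L$ is. Adding effective exceptional divisors does not change the volume. So by Theorem \ref{Main} the volume is $(L^3)+\Phi(\delta(L))$ whenever $\delta(L)$ is generic.

By Proposition \ref{PropJump}, $\vol$ is not three times differentiable at any point of $U$ for which $\delta(L)$ is a nonzero point of a Markov ray. These points are dense by Lemma \ref{LemPath}.
\end{proof}

\section{Multigraded filtrations}\label{SecLoc}

Let $u=x_0+x_1+x_2+x_3$, and let $W\subset\PP^4$ be the hypersurface $x_0x_1x_2x_3x_4=u^5$. At a singular point, $u$ and two of the coordinates vanish. So the singular locus has dimension one, and $W$ is normal. The ring $R$ of Theorem \ref{ThmA} is the local ring of $W$ at $q=(0:0:0:0:1)$.

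We first construct a model which contains a Farey tetrahedron. Let $Y_1$ be the blowup of $q$. Write $x_a=ty_a$ with $(y_0:\cdots:y_3)\in\PP^3$, and let $y=\sum y_a$. Near the exceptional locus, $Y_1$ has the equation
$$
y_0y_1y_2y_3=ty^5.
$$
The exceptional divisor $t=0$ is the union of the four faces of the tetrahedron. Along it, $Y_1$ is smooth except at the six points $t=y_a=y_b=y=0$, one on each edge $e=ab$. At such a point, after absorbing a unit into $y_a$, the equation is $y_ay_b=ty^5$. This is a toric singularity. In terms of the values of $(y_a,y_b,y,t)$, its cone has the rays
$$
r_1=(1,0,0,1),\quad r_2=(0,1,0,1),\quad r_3=(0,5,1,0),\quad r_4=(5,0,1,0)
$$
in cyclic order. The first two are the faces $a$ and $b$.

Let $Y\rightarrow Y_1$ be the weighted blowup of the six points with weights $(3,3,1,1)$. It is the star subdivision at $r_0=\frac12(r_1+r_2+r_3+r_4)$. Let $G_e$ be the six exceptional divisors, $G=\sum G_e$, and let $E_a$ be the strict transforms of the faces. The four new cones are simplicial, so the $E_a$ and $G_e$ are $\QQ$-Cartier. The cone generated by $r_0,r_1,r_2$ is unimodular. So $Y$ is smooth and $\Delta=\sum E_a$ has simple normal crossings along the curves $C_e=C_{ab}$, and $(G_e\cdot C_e)=1$.

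The valuations of Theorem \ref{ThmA} are the six valuations $\nu_e={\rm ord}_{G_e}$. Explicitly, if $c\ne a,b$, then $\nu_{ab}$ is induced by the weights $4,4,2,1$ on the coordinates $x_a,x_b,u,x_c$.

The morphism $Y\rightarrow W$ is projective and is an isomorphism away from $q$, and $m_R\mathcal O_Y=\mathcal O_Y(-\Delta-G)$. Let $A$ be the pullback of a hyperplane of $\PP^4$. Then $h=A-\Delta-G$ is the pullback of a plane under the projection from $q$, so it is nef.

The section $y_b$ of $h$ vanishes on $E_b$, to order three on $G_{ab}$, and on the divisor of $r_3$, which does not meet $E_a$ on $Y$. Also $h$ is trivial on $G_{ab}$. We thus have the relations
\begin{equation}\label{Res}
\begin{array}{ll}
C_e\equiv h-3G_e\mbox{ and }\Delta+G\equiv-h&\mbox{on $E_a$, for }e\subset E_a,\\
G_{ab}\equiv-E_a-E_b&\mbox{on }G_{ab}.
\end{array}
\end{equation}
The first gives $(E_b\cdot C_{ab})=1-3=-2$, so $\Delta$ is a Farey tetrahedron.

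Let $D$ be a real combination of the ten divisors $E_a$ and $G_e$. By (\ref{Res}) we can write
\begin{equation}\label{Coef}
-D|_{E_a}\equiv\alpha_ah+\sum_{e\subset E_a}\beta_{a,e}C_e\quad\mbox{and}\quad-D|_{G_{ab}}\equiv\beta'_{a,b}E_a+\beta'_{b,a}E_b,
\end{equation}
with coefficients which are linear in $D$. Here $3\alpha_a=-(D\cdot F_a)$. For $D=\Delta+2G$, the degrees on the edges are zero, all $\beta_{a,e}$ are $\frac13$, and all $\beta'_{a,b}$ are $1$.

\begin{Lemma}\label{LemLoc} There are a neighborhood of $\Delta+2G$ in the space of balanced combinations of the $E_a$ and $G_e$, and an integer $r$, such that for $D$ in this neighborhood the divisor $L=rA-D$ satisfies $(L^3)>0$, and $L-\epsilon\Delta$ is large for all small $\epsilon>0$.
\end{Lemma}

\begin{proof} Apply (\ref{Coef}) to $D+\epsilon\Delta$. We have $\alpha_a=2\epsilon\ge0$. The number $\gamma$ is close to $0$, the $\beta_{a,e}$ are close to $\frac13$, and the $\beta'_{a,b}$ are close to $1$. This gives ii), and gives i) for curves in $G$.

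Choose $r$ so that $D+(\epsilon+\gamma)\Delta\le r(\Delta+G)$ throughout the neighborhood. If $Z$ is not contained in $\Delta\cup G$, then $((L-\epsilon\Delta-\gamma\Delta)\cdot Z)\ge r(h\cdot Z)\ge0$. Finally $(L^3)=5r^3-(D^3)$ is positive for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}] For $n=(n_e)\in\RR^6_{>0}$, put
$$
D_n=\sum n_eG_e,\qquad t_a=\frac16\sum_{e\subset E_a}n_e,\qquad D_n^0=D_n+\sum t_aE_a.
$$
Then $D_n^0$ is balanced by (\ref{EF}), and $D^0_{(2,\ldots,2)}=\Delta+2G$. Let $\delta(n)=\delta(-D_n^0)$. If $n_e=n_i$ for both edges of color $i$, then the $i$-th entry of $\delta(n)$ is $\frac13(n_1+n_2+n_3)-n_i$. So the linear map $n\mapsto\delta(n)$ is onto $\Pi$.

Suppose that $n\in\NN^6$ and that $r\ge\max n_e$ is an integer. Then $m_R^{mr}\subset I_{mn}$, so $H^0(W,\mathcal O_W(mr))$ maps onto $R/I_{mn}$. The kernel is $H^0(Y,\mathcal O_Y(m(rA-D_n)))$. Thus
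\begin{equation}\label{Len}
6P(n)=5r^3-\vol(rA-D_n).
\end{equation}
By homogeneity and continuity of the volume, (\ref{Len}) defines a continuous homogeneous extension of $P$ to $\RR_{>0}^6$.

Let $U$ be the cone over a small neighborhood of $(2,\ldots,2)$. For $n$ in this neighborhood and $r$ large, $rA-D_n=L+\sum t_aE_a$, where $L=rA-D_n^0$ is as in Lemma \ref{LemLoc}. By Theorem \ref{Main} and homogeneity,
$$
6P(n)=((D_n^0)^3)-\Phi(\delta(n))
$$
for all $n\in U$ such that $\delta(n)$ is generic. The first term is a cubic form in $n$. Conclusion 1) now follows from Proposition \ref{PropJump} and Lemma \ref{LemPath}.

By Lemma \ref{Lem3}, the rational $n\in U$ for which $\delta(n)$ is generic are dense. Fix such an $n$, which we may rescale to lie in the neighborhood above. Suppose that $\Theta$ is as in 2). After pulling back, we may assume that $\Theta$ lies on a smooth projective variety with a birational morphism $\mu$ to $Y$.

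By the negativity lemma \cite[Lemma 3.39]{KM}, $\Theta$ is effective. Since $\nu_e(\Theta)\ge n_e$, a second application shows that $\Theta\ge\mu^*D_n$. Choose $r$ large enough that $\Theta\le r\mu^*(\Delta+G)$. Then $r\mu^*A-\Theta$ is nef. It is nonnegative on curves over $q$ by hypothesis, and on all other curves because $h$ is nef. By (\ref{Len}), its self intersection is $5r^3-(\Theta^3)=\vol(rA-D_n)$. So $rA-D_n$ has a Zariski decomposition, which contradicts Theorem \ref{Main}.
\end{proof}

\begin{Remark} The ring $R$ is not regular. We do not know whether the conclusions of Theorem \ref{ThmA} can hold for a regular local ring of dimension three.
\end{Remark}

\end{document}
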